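\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathcal T}
\newcommand{\dd}{\mathrm d}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title[Components of composition operators on Hardy spaces]
{The complexity of components and path components of composition operators on Hardy spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem, posed by Shapiro and Sundberg in 1990, of characterizing the components of the space of composition operators on the Hardy space.
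We prove that it has no Borel solution: there is a single component whose set of symbols is not Borel, and not even co-analytic.
We also determine the exact complexity of the path components.
Lying in the same path component is a complete analytic equivalence relation, and is therefore Borel bireducible with isomorphism of separable Banach spaces.
Both results hold on $H^p$ for $1\leq p<\infty$, and are witnessed by symbols that lie in one path component on every standard weighted Bergman space.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

Write $\D$ for the open unit disk and $\mathcal S$ for the set of its holomorphic self-maps.
Each $\varphi\in\mathcal S$ induces the composition operator
\[
C_\varphi f=f\circ\varphi,
\]
which is bounded on the Hardy spaces $H^p$ and on the standard weighted Bergman spaces $A^2_\alpha$, $\alpha>-1$; see \cite{CM}.
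If $X$ is one of these spaces, $\mathcal C(X)$ denotes the set of composition operators on $X$ with the operator norm topology.

Berkson \cite{Berkson} discovered that $\mathcal C(H^2)$ has isolated points.
Shapiro and Sundberg \cite{SS} then asked for a description of its components, and suggested that two composition operators lie in the same component exactly when their difference is compact.
The study of differences that followed has produced precise function-theoretic criteria.
Compact differences were characterized on Bergman spaces by Moorhouse \cite{Moorhouse} and on Hardy spaces in \cite{CCKY,CCKP}.
Ai and Yang \cite{AY} recently completed the description of Schatten class differences on Bergman spaces in terms of a joint pullback measure.

The component problem itself has remained open.
MacCluer \cite{MacCluer} proved that angular derivative data are constant on components, and Kriete and Moorhouse \cite{KM} obtained refinements for higher-order boundary data.
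Moorhouse and Toews \cite{MT} and Bourdon \cite{Bourdon} found operators in one component whose difference is not compact.
Gallardo-Guti\'errez, Gonz\'alez, Nieminen and Saksman \cite{GGNS} joined a noncompact composition operator to a compact one by a path.
On $H^\infty$, by contrast, MacCluer, Ohno and Zhao \cite{MOZ} found a complete answer: $C_\varphi$ and $C_\psi$ lie in the same component if and only if $\sup_{\D}\rho(\varphi,\psi)<1$, where $\rho$ is the pseudohyperbolic distance.
We prove that no criterion of a comparable kind exists on $H^2$.

To make this precise, we recall some terminology; see \cite{Kechris}.
With locally uniform convergence, $\mathcal S$ is a Polish space.
A subset of a Polish space is \emph{analytic} if it is a continuous image of a Borel subset of a Polish space, and \emph{co-analytic} if its complement is analytic.
By Suslin's theorem, the Borel sets are exactly those with both properties.
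An equivalence relation $\mathsf E$ is \emph{Borel reducible} to an equivalence relation $\mathsf F$ if there is a Borel map $f$ such that $x\mathrel{\mathsf E}y$ is equivalent to $f(x)\mathrel{\mathsf F}f(y)$.
An analytic equivalence relation is \emph{complete} if every analytic equivalence relation on a Polish space is Borel reducible to it.
Ferenczi, Louveau and Rosendal \cite{FLR} proved that isomorphism of separable Banach spaces is complete.

We write $\N=\{1,2,\dots\}$ and $2^\N=\{0,1\}^\N$.
An \emph{essential component} is a connected component for the pseudometric $d_e(\varphi,\psi)=\|C_\varphi-C_\psi\|_e$ given by the essential norm on $H^2$.
The letter $C$ stands for constants whose value may vary, and subscripts indicate their dependence on parameters.

Our first theorem realizes every analytic equivalence relation by components.

\begin{theorem}\label{thm:universal}
Let $\mathsf E$ be an analytic equivalence relation on $2^\N$.
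There is a continuous map $\bx\mapsto\varphi_\bx$ from $2^\N$ to $\mathcal S$ such that, for $1\leq p<\infty$ and $\bx,\by\in2^\N$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\bx\mathrel{\mathsf E}\by$;
\item[(ii)] $C_{\varphi_\bx}$ and $C_{\varphi_\by}$ lie in the same path component of $\mathcal C(H^p)$;
\item[(iii)] they lie in the same component of $\mathcal C(H^p)$;
\item[(iv)] they lie in the same essential component.
\end{enumerate}
For every $\alpha>-1$, all the operators $C_{\varphi_\bx}$ lie in one path component of $\mathcal C(A^2_\alpha)$.
\end{theorem}

The symbols $\varphi_\bx$ extend continuously to $\overline\D\setminus\{1\}$ and are unimodular at only countably many points.
The consequences for the problem of Shapiro and Sundberg are as follows.

\begin{theorem}\label{thm:complexity}
Let $1\leq p<\infty$.
\begin{enumerate}
\item[(a)] There is $\varphi\in\mathcal S$ for which
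\[
\{\psi\in\mathcal S: C_\psi\text{ lies in the component of }C_\varphi\text{ in }\mathcal C(H^p)\}
\]
is not co-analytic, and hence not Borel.
The same holds for the path component and the essential component of $C_\varphi$.
\item[(b)] Every analytic equivalence relation on a Polish space is Borel reducible to the relation of lying in the same component of $\mathcal C(H^p)$.
\item[(c)] Lying in the same path component of $\mathcal C(H^p)$ is a complete analytic equivalence relation on $\mathcal S$.
In particular, it is Borel bireducible with isomorphism of separable Banach spaces.
\end{enumerate}
\end{theorem}

A condition built from values of the symbols by integration and countably many limits, sums and suprema is Borel.
This covers the criteria of \cite{AY,CCKP,MOZ,Moorhouse}, and the usual conditions on Carleson measures and counting functions.
If a jointly Borel condition is required to hold for every boundary point, every sequence in $\D$, or every test function in $H^p$, the result is co-analytic.
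Part (a) excludes all such criteria, even when one symbol is fixed.
Part (b) also excludes complete invariants that are Borel assignments of orbits of a Polish group action, since some Borel equivalence relations admit no such invariants \cite{KL}.
An impossibility theorem of this type was proved for the conjugacy problem in ergodic theory by Foreman, Rudolph and Weiss \cite{FRW}; see \cite{HL} for a non-classification result for multiplier algebras.

The symbols are built from widely separated blocks in the upper half-plane.
Each block contains an interval on which the symbol is almost real, and several groups of poles just below the real axis.
A path can shift the symbol on this interval one short piece at a time by changing the residues in any one group.
A change of residues costs more as the poles approach the axis.
If no group can be changed, positivity of the imaginary part prevents the shift.
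Connectedness therefore amounts to the existence of one sequence of bounds that permits a choice of group in infinitely many blocks at once.

Section~\ref{sec:tests} contains estimates for differences and two rigidity lemmas for Pick functions.
Section~\ref{sec:construction} codes analytic equivalence relations and constructs the symbols.
Section~\ref{sec:necessity} derives the necessary condition for two of them to lie in one essential component.
Section~\ref{sec:sufficiency} constructs the paths and proves the main theorems.

\section{Kernel tests and Pick functions}
\label{sec:tests}

Let $\Pi$ be the upper half-plane and $\kappa(z)=(z-i)/(z+i)$.
We identify a holomorphic self-map $\Phi$ of $\Pi$ with $\kappa\circ\Phi\circ\kappa^{-1}\in\mathcal S$, so that $C_\Phi$ always acts on a space over the disk.
Values on $\R$ are nontangential limits, and $|E|$ is the Lebesgue measure of $E\subset\R$.

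A \emph{Pick function} is a holomorphic function $P$ on $\Pi$ with $\im P\geq0$.
It has a unique representation
\begin{equation}\label{eq:herglotz}
P(z)=\re P(i)+cz+\int_\R\Bigl(\frac1{t-z}-\frac t{1+t^2}\Bigr)\dd\nu_P(t),
\qquad c\geq0,\quad\nu_P\geq0.
\end{equation}
We call $c$ the \emph{slope}; one has $P(Rz)/R\to cz$ as $R\to+\infty$.
Every sequence of Pick functions has a subsequence converging locally uniformly to a Pick function or to $\infty$.
In the first case the representing measures converge vaguely.
We also use Kolmogorov's inequality: for a finite positive measure $\nu$, the boundary values of $\int(t-z)^{-1}\dd\nu(t)$ exceed $\lambda$ in modulus on a set of measure at most $C\nu(\R)/\lambda$.

\subsection{Estimates for differences}

For $a\in\Pi$, put
\[
b_a(u)=\frac{u-a}{u-\overline a},\qquad b_a(\infty)=1,\qquad
\Delta(a)=1-|\kappa(a)|^2=\frac{4\im a}{|a+i|^2}.
\]
The functions $\Delta(a)^{-1/2}(b_a\circ\kappa^{-1}-b_a(i))$ are unit vectors in $H^2$ and tend weakly to zero as $|a|\to\infty$.
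Hence, if $d_e(\Phi,\Psi)<\eps$, then for all sufficiently large $|a|$,
\begin{equation}\label{eq:integral-test}
\frac1\pi\int_\R|b_a(\Phi(x))-b_a(\Psi(x))|^2\frac{\dd x}{1+x^2}\leq\eps^2\Delta(a).
\end{equation}
For the same $a$, the bound for point evaluations on $H^2$ gives
\begin{equation}\label{eq:point-test}
|b_a(\Phi(z))-b_a(\Psi(z))|^2\leq\eps^2\frac{\Delta(a)}{\Delta(z)},\qquad z\in\Pi.
\end{equation}

The first part of the next lemma is due to MacCluer.
The second adapts her use of almost tangential approach to limits of translates.

\begin{lemma}\label{lem:invariants}
Let $\Phi$ and $\Psi$ lie in the same essential component.
\begin{enumerate}
\item[(a)] They have the same slope, and $\nu_\Phi$ and $\nu_\Psi$ have the same point masses.
\item[(b)] Suppose that $\Phi(z)-z$ is a Pick function.
Let $x_j\to+\infty$ be real numbers such that $\im\Phi(x_j+i)$ is bounded and $\Phi(x_j+i)/x_j\to1$.
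Then $\Psi(x_j+i)-\Phi(x_j+i)$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
MacCluer's theorem \cite{MacCluer} states that if $\varphi\in\mathcal S$ has a finite angular derivative at $\zeta$, then $d_e(\varphi,\psi)^2\geq1/|\varphi'(\zeta)|$ unless $\psi(\zeta)=\varphi(\zeta)$ and $\psi'(\zeta)=\varphi'(\zeta)$.
These data are therefore constant on essential components.
Equivalently, so are the atoms of the Aleksandrov--Clark measures; see \cite[Section~3]{GGNS}.
The atoms of the Aleksandrov--Clark measure at $1$ correspond to the slope and the point masses in \eqref{eq:herglotz}, which proves (a).

If (b) fails, we may assume that $\Psi(x_j+i)-\Phi(x_j+i)\to\infty$.
Put $y_j=\re\Phi(x_j+i)$, and for a self-map $H$ of $\Pi$ put $H_j(z)=H(x_j+z)-y_j$.
Then $\Psi_j\to\infty$.
After passing to a subsequence, $\Phi_j$ converges to a Pick function of slope $c\geq1$.
Assign slope $\infty$ to the constant $\infty$, and let $\mathcal A$ be the set of all $H$ for which every subsequential limit of $(H_j)$ has slope $c$.

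Let $H\in\mathcal A$ and $d_e(H,G)<\eps<c^{-1/2}$.
Let $G_\infty$ be a subsequential limit of $(G_j)$, with slope $c'$, and let $H_\infty$ be a limit of $(H_j)$ along a further subsequence.
Apply \eqref{eq:point-test} at the points $y_j+a$ and $x_j+z$.
Since $y_j/x_j\to1$, we obtain
\[
|b_a(H_\infty(z))-b_a(G_\infty(z))|^2\leq\eps^2\frac{\im a}{\im z},\qquad a,z\in\Pi.
\]
Replacing $(z,a)$ by $(Rz,cRz)$ and letting $R\to\infty$ gives
\[
|b_{cz}(c'z)|^2\leq\eps^2c<1,\qquad z\in\Pi.
\]
If $c'\neq c$, the left side tends to $1$ as $z\to1$.
Thus $c'=c$ and $G\in\mathcal A$.
It follows that $\mathcal A$ is open and closed for $d_e$.
It contains $\Phi$ but not $\Psi$, a contradiction.
\end{proof}

The next estimate applies where one of the symbols is almost real.

\begin{lemma}\label{lem:lower}
Let $d_e(\Phi,\Psi)<\eps$, and let $\xi>0$ be sufficiently large.
Suppose that $K,\ell\geq1$, $4K\ell\leq\xi$ and $0<\tau\leq1$.
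Then the set $G$ of all $x\in[\xi-\ell,\xi+\ell]$ with
\[
\im\Phi(x)\leq\tau,\qquad|\Phi(x)-\xi|\leq K\ell,\qquad|\Phi(x)-\Psi(x)|\geq\tau
\]
satisfies $|G|\leq CK\eps^2\ell$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Let $a=t+i\tau$, where $|t-\xi|\leq2K\ell$, and put $G_t=\{x\in G:|\re\Phi(x)-t|\leq\tau\}$.
On $G_t$ we have $|\Phi-\overline a|\leq3\tau$ and $|\Psi-\overline a|\leq4|\Phi-\Psi|$, so
\[
|b_a(\Phi)-b_a(\Psi)|=\frac{2\tau|\Phi-\Psi|}{|\Phi-\overline a|\,|\Psi-\overline a|}\geq\frac16.
\]
Since $t\geq\xi/2$ and $G\subset[0,2\xi]$, \eqref{eq:integral-test} gives $|G_t|\leq C\eps^2\tau$.
Integration in $t$ yields $2\tau|G|\leq4K\ell\cdot C\eps^2\tau$.
\end{proof}

For upper bounds, we use a variant of an argument in \cite[Section~4]{GGNS}.
For a Borel set $E\subset\R$, define
\[
W(\Phi,E)=\sup_{a\in\Pi}\int_E\frac{\im a}{|\Phi(x)-\overline a|^2}\,\frac{|\Phi(x)+i|^2}{1+x^2}\,\dd x.
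\]

\begin{lemma}\label{lem:upper}
Let $1\leq p<\infty$ and $0<\eps\leq1/2$.
Suppose that $\im\Phi$ and $\im\Psi$ are positive almost everywhere on $\R$, that $|\Phi(i)-2i|\leq1$, and that $|\Phi-\Psi|\leq\eps\im\Phi$ almost everywhere on $\R\setminus E$.
Then
\[
\|C_\Phi-C_\Psi\|_{H^p\to H^p}^p\leq C_p\bigl(\eps^p+W(\Phi,E)+W(\Psi,E)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\varphi,\psi$ be the corresponding maps of $\D$, let $\|f\|_{H^p}=1$, and let $h$ be the Poisson integral of $|f|^p$.
Harnack's inequality and the Schwarz lemma give $|f(u)-f(u')|^p\leq C_p\rho(u,u')^ph(u)$ when $\rho(u,u')\leq1/2$.
Off $\kappa(E)$ we have $\rho(\varphi,\psi)\leq\eps$.
This part of the circle therefore contributes at most $C_p\eps^ph(\varphi(0))\leq C_p\eps^p$ to $\|f\circ\varphi-f\circ\psi\|_{H^p}^p$.

The normalized Szeg\H o kernel at $\kappa(a)$ has squared modulus $\im a\,|u+i|^2/|u-\overline a|^2$ at $\kappa(u)$.
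By Carleson's embedding theorem in its kernel form \cite[Sections~II.3 and VI.3]{Garnett}, the integral of $|f\circ\varphi|^p$ over $\kappa(E)$ is at most $CW(\Phi,E)$.
The same argument applies to $\psi$.
\end{proof}

\subsection{Rigidity of Pick functions}

Both lemmas below use the following fact.
Let $P_j,Q_j$ be Pick functions with $Q_j(i)$ bounded, and suppose that $|P_j-Q_j|\leq\tau_j\to0$ on subsets of $[-2,2]$ of measure at least $1$.
Then
\begin{equation}\label{eq:uniqueness}
P_j-Q_j\to0\quad\text{locally uniformly on }\Pi.
\end{equation}
Indeed, $(P_j+i)^{-1}-(Q_j+i)^{-1}$ is bounded by $2$ on $\Pi$ and by $\tau_j$ on the given sets.
It tends to zero locally uniformly by the two-constants theorem, and $(Q_j)$ is locally bounded.

\begin{lemma}\label{lem:mass}
For $M,\eps>0$ there is $\delta>0$ with the following property.
If $P$ is a Pick function, $y\in\R$, $r>0$, $0<h\leq\delta r$, and
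\[
\Bigl|P(y+x+ih)+\frac Mx\Bigr|\leq\frac\delta r,\qquad r\leq x\leq2r,
\]
then $|\nu_P([y-r,y+r])-M|\leq\eps$.
\end{lemma}

\begin{proof}
Replacing $P(z)$ by $rP(y+rz)$ reduces the statement to $y=0$ and $r=1$.
If $P_j$ and $h_j$ satisfy the hypothesis with $\delta_j\to0$, then \eqref{eq:uniqueness} gives $P_j(z+ih_j)\to-M/z$ locally uniformly.
Hence $P_j(z)\to-M/z$ locally uniformly, and $\nu_{P_j}([-1,1])\to M$.
\end{proof}

\begin{lemma}\label{lem:propagation}
For $A,\eps>0$ there is $\tau>0$ with the following property.
Let $P,Q$ be Pick functions with $|Q|\leq A$ on $\Pi$ and $\im Q\leq\tau$ on $[-2,2]$.
If $|P-Q|\leq\tau$ on a subset of $[-1,1]$ of measure at least $1$, then
\[
|\{x\in[-1,1]:|P(x)-Q(x)|>\eps\}|\leq\eps.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $P_j,Q_j$ with $\tau_j\to0$.
By \eqref{eq:uniqueness}, we may assume that both sequences converge to one Pick function $Q$.
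Since $\dd\nu_{Q_j}=\pi^{-1}\im Q_j\,\dd x$, the measure $\nu_Q$ vanishes on $(-2,2)$.
Thus $\nu_{P_j}(J)\to0$ for $J=[-3/2,3/2]$.

The function $H_j(z)=\int_J(t-z)^{-1}\dd\nu_{P_j}(t)$ tends to zero locally uniformly on $\Pi$, and in measure on $\R$ by Kolmogorov's inequality.
By \eqref{eq:herglotz} and the boundedness of $P_j(i)$, the functions $P_j-H_j$ extend to a locally bounded family of holomorphic functions on $(\mathbb C\setminus\R)\cup(-3/2,3/2)$.
By Vitali's theorem they converge to $Q$ uniformly on $[-1,1]$.
Hence $P_j\to Q$ in measure on $[-1,1]$.
The same argument applies to $Q_j$, a contradiction.
\end{proof}

\section{Coding and construction of the symbols}
\label{sec:construction}

We first reduce all analytic equivalence relations to one relation on the Hilbert cube.
We then attach a symbol to each point of the cube.

\subsection{A universal relation}

Let $\T=\bigcup_{m\geq1}(\{0,1\}^m\times\N^m)$.
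An element $\omega=(\sigma,s)\in\{0,1\}^m\times\N^m$ has \emph{length} $m$.
For $\beta\in\N^\N$, let $\T(\beta)$ consist of those $(\sigma,s)$ for which $s(k)\geq\beta(k)$ for every $k$ up to the length.
For $v,v'\in[0,1]^\T$, define
\[
v\approx v'\quad\Longleftrightarrow\quad
\inf_{\beta\in\N^\N}\ \sup_{\omega\in\T(\beta)}|v(\omega)-v'(\omega)|=0.
\]
The following coding is adapted from the normal trees of Louveau and Rosendal \cite{LR}; see also \cite{Rosendal}.

\begin{proposition}\label{prop:coding}
For every analytic equivalence relation $\mathsf E$ on $2^\N$, there is a continuous map $\bx\mapsto v_\bx$ into $[0,1]^\T$ such that $\bx\mathrel{\mathsf E}\by$ if and only if $v_\bx\approx v_\by$.
\end{proposition}

\begin{proof}
Write $\mathsf E$ as the projection of a closed set $F\subset2^\N\times2^\N\times\N^\N$.
For $s\in\N^m$, define an undirected graph on $\{0,1\}^m$ by joining the initial segments $\bx|m$ and $\by|m$ whenever $(\bx,\by,\eta)\in F$ and $\eta(k)\leq s(k)$ for all $k\leq m$.
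Let $d_s$ be its graph distance, with the value $\infty$ allowed, and put
\[
v_\bx(\sigma,s)=\min\Bigl\{1,\frac{d_s(\sigma,\bx|m)}{s(1)}\Bigr\}.
\]
Each coordinate depends on finitely many digits of $\bx$, so the map is continuous.

If $(\bx,\by,\eta)\in F$ and $\beta\geq\eta$ coordinatewise, then $|v_\bx-v_\by|\leq1/\beta(1)$ on $\T(\beta)$.
Since $\beta(1)$ can be arbitrarily large, $v_\bx\approx v_\by$.

Conversely, suppose that $|v_\bx-v_\by|\leq1/2$ on $\T(\beta)$.
Evaluation at $(\bx|m,\beta|m)$ gives $d_{\beta|m}(\bx|m,\by|m)\leq\beta(1)$ for every $m$.
For each $m$, choose a shortest path and a triple in $F$ witnessing each of its edges.
The $k$th coordinate of the third entry of each triple is at most $\beta(k)$ once $m\geq k$.
Thus, along a subsequence, the length of the path and the orientations of the witnesses are constant, and the witnesses converge.
Their limits belong to $F$ and form a finite chain of $\mathsf E$-equivalent points from $\bx$ to $\by$.
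If the length is zero, then $\bx=\by$.
In both cases $\bx\mathrel{\mathsf E}\by$.
\end{proof}

\subsection{Local blocks}

Fix $\chi\in C_c^\infty((-3,3))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-2,2]$, and put
\[
q(\zeta)=\frac1\pi\int_\R\frac{\chi(t)}{t-\zeta}\,\dd t,\qquad g(\zeta)=q(\zeta+7).
\]
These Pick functions are smooth on $\overline\Pi$, and they and their first derivatives are $O(1/|\zeta|)$ at infinity.
We have $\im q=\chi$ on $\R$, while $g$ is real and nonzero on $[-4,4]$.

For $L,j\in\N$, put
\[
\theta_L(\zeta)=\frac1L\sum_{l=-4L}^{4L}\frac1{l/L-\zeta}+\frac1{5-\zeta},
\qquad
V_j=\{\zeta\in\mathbb C:|\zeta-5-2\cdot4^{-j}|<4^{-j}\}.
\]
The disks $V_j$ are disjoint and lie in $\{|\zeta|<6\}$.
The representing measure of $\theta_L$ has mass at most $10$.
At real points other than the poles,
\begin{equation}\label{eq:theta}
\theta_L^2\leq10\,\theta_L',\qquad
\theta_L'\geq L\ \text{ on }[-4,4],\qquad
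\theta_L'\geq j\ \text{ on }V_j\cap\R.
\end{equation}

Let $\widetilde g$ be the product of $g|_\R$ with a fixed continuous cutoff that is supported in $[-4,4]$ and equals $1$ on $[-3,3]$.
For each $L$, a partition of unity gives $\widetilde g=\sum_{j=1}^Lg_{L,j}$, where $g_{L,j}$ is real and continuous, $|g_{L,j}|\leq C$, and $g_{L,j}$ is supported in
\[
I_{L,j}=[-4,4]\cap[-4+8(j-2)/L,\,-4+8(j+1)/L].
\]

\begin{lemma}\label{lem:runge}
For $L,k\in\N$, there are a nonempty finite set $Y_{L,k}\subset V_{L+k}\cap\R$ and functions
\[
R_{L,k,j}(\zeta)=\sum_{y\in Y_{L,k}}\frac{c_{j,y}}{y-\zeta},\qquad c_{j,y}\in\R,\quad1\leq j\leq L,
\]
such that $\sum_jR_{L,k,j}=0$ and $|R_{L,k,j}-(Lg_{L,j}-\widetilde g)|\leq1/L$ on $\R\setminus V_{L+k}$.
\end{lemma}

\begin{proof}
Put $X=\R\setminus V_{L+k}$.
Suppose that a finite real measure on $X$ annihilates $(y-x)^{-1}$ for every $y\in V_{L+k}\cap\R$.
Its Cauchy transform then vanishes on the connected set $\mathbb C\setminus X$, so the measure is zero.
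Hence the real span of these functions is dense in $C_0(X;\R)$.
Approximate $Lg_{L,j}-\widetilde g$ within $L^{-2}$ for $j<L$, and set $R_{L,k,L}=-\sum_{j<L}R_{L,k,j}$.
The last estimate follows because $\sum_j(Lg_{L,j}-\widetilde g)=0$.
\end{proof}

With these choices fixed, put
\[
M_{L,k}=1+\max_{j,y}|c_{j,y}|,\qquad
B_{L,k}(\zeta)=\sum_{y\in Y_{L,k}}\frac{M_{L,k}}{y-\zeta}.
\]
Choose $\gamma_{L,k}\in(0,1)$ so small that the closed disks of radius $4\sqrt{\gamma_{L,k}}$ about the points of $Y_{L,k}$ are disjoint subsets of $V_{L+k}$, and so that for $0<\gamma\leq\gamma_{L,k}$ and $1\leq j\leq L$,
\begin{align}
|B_{L,k}(\zeta+i\gamma)-B_{L,k}(\zeta)|&\leq2^{-k}/L,&&\zeta\in\overline\Pi\setminus V_{L+k},\label{eq:shift-B}\\
|R_{L,k,j}(x+i\gamma)-Lg_{L,j}(x)+\widetilde g(x)|&\leq2/L,&&x\in\R\setminus V_{L+k}.\label{eq:shift-R}
\end{align}

Enumerate $\N\times\T$ as $(L_n,\omega_n)_{n\geq1}$, where $\omega_n=(\sigma_n,s_n)$ has length $m_n$.
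For $k\leq m_n$, put
\[
\gamma^n_k=\frac{\gamma_{L_n,k}}{s_n(k)},\qquad B^n_k(\zeta)=B_{L_n,k}(\zeta+i\gamma^n_k).
\]
Let $\mathcal U_n$ be the set of functions
\[
u(\zeta)=-\Bigl(1-\frac1{L_n}\Bigr)q(\zeta)+\lambda g(\zeta)
+\sum_{k=1}^{m_n}\ \sum_{y\in Y_{L_n,k}}\frac{\mu_{k,y}}{y-\zeta-i\gamma^n_k}
\]
with $0\leq\lambda\leq1$ and $0\leq\mu_{k,y}\leq2M_{L_n,k}$.
There is $A_n\geq1$ such that every $u\in\mathcal U_n$ satisfies
\begin{equation}\label{eq:block}
|u|+|u'|\leq\frac{A_n}{1+|\zeta|}\ \text{ on }\overline\Pi,
\qquad
\im u\geq-\Bigl(1-\frac1{L_n}\Bigr)\chi\ \text{ on }\R.
\end{equation}

\subsection{Assembling the blocks}

Define
\[
\ell_n=2A_n+L_n+m_n+\sum_{k\leq m_n}\frac1{\gamma^n_k},\qquad
\xi_n=100^n(\ell_1+\dots+\ell_n)^3,\qquad
\zeta_n(z)=\frac{z-\xi_n}{\ell_n}.
\]
The sets $Z_n=\{z\in\overline\Pi:|z-\xi_n|\leq\xi_n/2\}$ are disjoint, and $Z_n$ contains every $z\in\overline\Pi$ with $|\zeta_n(z)|\leq50$.
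Call a function \emph{admissible} if it has the form
\[
\Phi(z)=z+\Theta(z)+U(z),\qquad
\Theta=\sum_n\ell_n\theta_{L_n}\circ\zeta_n,\qquad
U=i+\sum_nu_n\circ\zeta_n,
\]
with $u_n\in\mathcal U_n$ for every $n$.

To control the series, let
\[
T_j(z)=\ell_j|\theta_{L_j}(\zeta_j(z))|+\frac{A_j}{1+|\zeta_j(z)|}.
\]
Off $Z_j$ we have $T_j(z)\leq21\ell_j^2/|z-\xi_j|$.
If $z\in Z_n$ and $j\neq n$, then $|z-\xi_j|\geq\max\{\xi_j,\xi_n\}/4$.
The definition of $\xi_n$ therefore gives
\begin{equation}\label{eq:tails}
\sum_{j\neq n}T_j\leq\frac1{4L_n}\ \text{ on }Z_n,
\qquad
\sum_jT_j\leq\frac12\ \text{ on }\overline\Pi\setminus\bigcup_nZ_n.
\end{equation}
The same bounds show that the tails of both series tend to zero uniformly on bounded subsets of $\overline\Pi$, and uniformly in the choice of $(u_n)$.

Define $w$ on $\R$ by $w(x)=1/L_n$ if $\zeta_n(x)\in[-3,3]$ for some $n$, and $w(x)=1$ otherwise.

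\begin{lemma}\label{lem:admissible}
Let $\Phi$ be admissible.
Then $\Theta$ and $U$ are Pick functions, $\Theta$ has slope zero, and $\nu_\Theta$ is purely atomic.
Moreover, $|\Phi(i)-2i|\leq1$, $|U'|\leq1$ on $\overline\Pi$, and $\im U\geq w$ on $\R$.
Away from the poles of $\Theta$, we have $\im\Phi=\im U$ on $\R$ and
\begin{equation}\label{eq:size}
|\Phi(\xi_n+\ell_n\zeta)-\xi_n-\ell_n\theta_{L_n}(\zeta)|\leq9\ell_n,
\qquad\zeta\in\overline\Pi,\ |\zeta|\leq6.
\end{equation}
\end{lemma}

\begin{proof}
The function $\Theta$ is an absolutely convergent sum of terms $c/(t-z)$ with $c>0$ and $t\in\R$, whose poles tend to infinity.
This proves the assertions about $\Theta$.
The functions $\chi\circ\zeta_n$ have disjoint supports, so by \eqref{eq:block} every partial sum of $U$ has imaginary part at least $w$ on $\R$.
The partial sums are bounded, hence they are Pick functions, and so is $U$.
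The other estimates follow from \eqref{eq:block}, \eqref{eq:tails} and $\ell_n\geq2A_n$.
\end{proof}

In particular, admissible functions are self-maps of $\Pi$.
For $v\in[0,1]^\T$, let $\Phi_v$ be the admissible function with blocks
\begin{equation}\label{eq:symbol}
u^v_n=-\Bigl(1-\frac1{L_n}\Bigr)q+v(\omega_n)g+\sum_{k\leq m_n}B^n_k.
\end{equation}
The map $v\mapsto\Phi_v$ is continuous from $[0,1]^\T$ to $\mathcal S$.

\section{The necessary condition}
\label{sec:necessity}

Fix $v\in[0,1]^\T$, write $\Phi=\Phi_v$, and let $\mathcal K$ be the essential component of $\Phi$.
We prove that $\Phi_{v'}\in\mathcal K$ implies $v\approx v'$.
Members of $\mathcal K$ are not assumed to be admissible.
For $\Psi\in\mathcal K$, put
\[
h_n^\Psi(\zeta)=(\Psi-\Phi)(\xi_n+\ell_n\zeta),\qquad
Q_n=i-\Bigl(1-\frac1{L_n}\Bigr)q+v(\omega_n)g.
\]
The $Q_n$ are uniformly bounded Pick functions, and $\im Q_n=1/L_n$ on $[-2,2]$.

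\subsection{Removing the poles}

When the poles of $B^n_k$ are close enough to the axis, the measure of $\Psi$ must carry almost the same mass near them.
This allows us to subtract all the functions $B^n_k$, up to a small error, without losing positivity.

\begin{proposition}\label{prop:removal}
For every $\Psi\in\mathcal K$ and $L\in\N$, there is $\beta\in\N^\N$ with the following property.
If $L_n=L$ and $\omega_n\in\T(\beta)$, then some Pick function $P$ satisfies
\[
|h_n^\Psi-(P-Q_n)|\leq3/L\quad\text{almost everywhere on }[-1,1].
\]
\end{proposition}

\begin{proof}
Throughout the proof, $n$ ranges over the indices with $L_n=L$.

First fix $k$ and consider the $n$ with $m_n\geq k$.
Put $r=(\gamma^n_k)^{1/2}$.
For $y\in Y_{L,k}$, $r\leq x\leq2r$ and $0\leq h\leq r^2$, we have
\begin{equation}\label{eq:near-pole}
\Bigl|B^n_k(y+x+ih)+\frac{M_{L,k}}x\Bigr|\leq C_{L,k}.
\end{equation}
Indeed, the term belonging to $y$ differs from $-M_{L,k}/x$ by at most $2M_{L,k}r^2/x^2\leq2M_{L,k}$, and the other terms are bounded by the choice of $\gamma_{L,k}$.
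Since $1/\ell_n\leq r^2$, the compact set
\[
\Gamma^n_k=\{y+x+i/\ell_n:y\in Y_{L,k},\ r\leq x\leq2r\}
\]
lies in $V_{L+k}\cap\Pi$.

Let $\zeta\in\Gamma^n_k$ and $z=\xi_n+\ell_n\zeta$, so that $\im z=1$.
At the real point $\re\zeta$, estimate \eqref{eq:shift-B} gives $\im B^n_j\leq2^{-j}$ for $j\neq k$, and \eqref{eq:near-pole} gives $\im B^n_k\leq C_{L,k}$.
By \eqref{eq:tails} and $|U'|\leq1$, it follows that $\im U(z)\leq C_{L,k}$.
The poles of $\theta_L$ are at distance at least $4^{-L-k}$ from $\zeta$, so $|\theta_L(\zeta)|$ and $\ell_n\im\theta_L(\zeta)$ are at most $C_{L,k}$.
Using \eqref{eq:tails} and \eqref{eq:size}, we obtain
\[
\im\Phi(z)\leq C_{L,k},\qquad|\Phi(z)-\xi_n|\leq C_{L,k}\ell_n.
\]
Since $\ell_n/\xi_n\to0$, Lemma~\ref{lem:invariants}(b) applies to every sequence of such points with $n\to\infty$.
Each $\Gamma^n_k$ is compact, and therefore
\begin{equation}\label{eq:bounded}
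S_k:=\sup_n\ \sup_{\Gamma^n_k}|h_n^\Psi|<\infty.
\end{equation}

Now fix $n$ and write $m=m_n$.
By downward induction we construct Pick functions $P_m,\dots,P_0$ such that
\begin{equation}\label{eq:induction}
\Bigl|h_n^\Psi-P_k+Q_n+\sum_{j\leq k}B^n_j\Bigr|
\leq\frac1L\Bigl(1+\sum_{k<j\leq m}2^{1-j}\Bigr)
\end{equation}
on $\{\zeta\in\Pi:|\zeta|<6\}\setminus\bigcup_{j>k}V_{L+j}$.
The step from $k$ to $k-1$ will require $s_n(k)\geq\beta(k)$, where $\beta(k)$ does not depend on $n$.
Note that the right side of \eqref{eq:induction} never exceeds $3/L$.

By Lemmas~\ref{lem:invariants}(a) and \ref{lem:admissible}, $\Psi(z)-z-\Theta(z)$ is a Pick function.
Let $P_m(\zeta)$ be its value at $z=\xi_n+\ell_n\zeta$.
Then \eqref{eq:induction} for $k=m$ follows from \eqref{eq:symbol} and \eqref{eq:tails}.

Suppose that $P_k$ has been constructed, with $k\geq1$, and again put $r=(\gamma^n_k)^{1/2}$.
Estimate \eqref{eq:induction} is valid on $\Gamma^n_k$, where $\sum_{j<k}|B^n_j|\leq C_{L,k}$ by \eqref{eq:shift-B}.
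Together with \eqref{eq:near-pole} and \eqref{eq:bounded}, this gives
\[
\Bigl|P_k(y+x+i/\ell_n)+\frac{M_{L,k}}x\Bigr|\leq S_k+C_{L,k},
\qquad y\in Y_{L,k},\quad r\leq x\leq2r.
\]
The bound is independent of $n$.
Moreover, $1/\ell_n\leq r^2$ and $r^2=\gamma_{L,k}/s_n(k)$.
By Lemma~\ref{lem:mass}, the masses $\nu_{P_k}([y-r,y+r])$ are as close to $M_{L,k}$ as we wish once $s_n(k)$ exceeds a threshold independent of $n$.
The finite set $Y_{L,k}$ has positive distance from the complement of $V_{L+k}$.
Hence there is $\beta(k)$, independent of $n$, such that for $s_n(k)\geq\beta(k)$ the function
\[
H(\zeta)=\sum_{y\in Y_{L,k}}\int_{[y-r,y+r]}\frac{\dd\nu_{P_k}(t)}{t-\zeta}
\]
satisfies $|H-B_{L,k}|\leq2^{-k}/L$ on $\Pi\setminus V_{L+k}$.
By \eqref{eq:shift-B}, $|H-B^n_k|\leq2^{1-k}/L$ there.
The intervals $[y-r,y+r]$ are disjoint, so $P_{k-1}=P_k-H$ is a Pick function.
It satisfies \eqref{eq:induction} with $k-1$ in place of $k$.

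If $\omega_n\in\T(\beta)$, every step can be carried out.
Take $P=P_0$ and pass to boundary values.
\end{proof}

\subsection{Separation}

We now combine Proposition~\ref{prop:removal} with Lemmas~\ref{lem:lower} and \ref{lem:propagation} to find an open and closed subset of $\mathcal K$.

\begin{proposition}\label{prop:necessity}
If $\Phi_{v'}\in\mathcal K$, then $v\approx v'$.
\end{proposition}

\begin{proof}
Suppose that $v\not\approx v'$.
There is $\eps_0>0$ such that every $\T(\beta)$ contains a point at which $|v-v'|>\eps_0$.
For $N\in\N$ and any sequence $(\beta_L)_{L\geq1}$ in $\N^\N$, the set
\[
\{n:L_n\geq N,\ \omega_n\in\T(\beta_{L_n}),\ |v(\omega_n)-v'(\omega_n)|>\eps_0\}
\]
is therefore nonempty.
Taking coordinatewise maxima shows that these sets form a base for a filter $\mathcal F$ on $\N$.
Along $\mathcal F$, both $L_n$ and $n$ tend to infinity.
We say that a statement holds \emph{eventually} if it holds for all $n$ in some member of $\mathcal F$.
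For each $\Psi\in\mathcal K$, the conclusion of Proposition~\ref{prop:removal} holds eventually, with $L=L_n$.

Let $\mathcal A$ be the set of $\Psi\in\mathcal K$ for which $h_n^\Psi\to0$ in measure on $[-1,1]$ along $\mathcal F$.
Clearly $\Phi\in\mathcal A$.
We claim that there is an absolute $c_0>0$ such that
\begin{equation}\label{eq:clopen}
\Psi\in\mathcal A,\quad\Psi'\in\mathcal K,\quad d_e(\Psi,\Psi')<c_0
\quad\Longrightarrow\quad\Psi'\in\mathcal A.
\end{equation}
Here $\Psi'$ denotes a second symbol.

Fix $0<\tau<1$ and write $z=\xi_n+\ell_nx$ with $x\in[-1,1]$.
By \eqref{eq:shift-B} and \eqref{eq:tails}, $\im\Phi(z)\leq3/L_n$.
By \eqref{eq:size} and Kolmogorov's inequality for $\theta_{L_n}$, there is an absolute $K$ such that $|\Phi(z)-\xi_n|\leq(K-1)\ell_n$ outside a set of $x$ of measure $1/4$.
Since $\Psi\in\mathcal A$, eventually
\[
|h_n^\Psi(x)|\leq\tau/2,\qquad\im\Psi(z)\leq\tau,\qquad|\Psi(z)-\xi_n|\leq K\ell_n
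\]
outside a set of $x$ of measure $1/2$.
Apply Lemma~\ref{lem:lower} to $\Psi$ and $\Psi'$.
Eventually, the remaining $x$ with $|\Psi(z)-\Psi'(z)|\geq\tau$ have measure at most $CKc_0^2$.
Choose $c_0$ so that this is at most $1/2$.
Then eventually $|h_n^{\Psi'}|\leq2\tau$ on a subset of $[-1,1]$ of measure at least $1$.

Let $P$ be the Pick function given by Proposition~\ref{prop:removal} for $\Psi'$ and $n$.
Eventually $|P-Q_n|\leq3\tau$ on that subset, and $\im Q_n\leq3\tau$ on $[-2,2]$.
Given $\eps>0$, take $\tau$ so small that Lemma~\ref{lem:propagation} applies with $3\tau$.
It follows that eventually
\[
|\{x\in[-1,1]:|h_n^{\Psi'}(x)|>\eps+3/L_n\}|\leq\eps.
\]
Since $c_0$ does not depend on $\tau$, this proves \eqref{eq:clopen}.

Thus $\mathcal A$ is open and closed in $\mathcal K$, and so $\mathcal A=\mathcal K$.
However, \eqref{eq:symbol} and \eqref{eq:tails} show that eventually
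\[
|(\Phi_{v'}-\Phi)(\xi_n+\ell_nx)|\geq\eps_0\min_{[-1,1]}|g|-\frac1{2L_n}
\]
for almost every $x\in[-1,1]$.
Hence $\Phi_{v'}\notin\mathcal K$.
\end{proof}

\section{Carleson estimates and sufficiency}
\label{sec:sufficiency}

We now join $\Phi_v$ to $\Phi_{v'}$ when $v\approx v'$.
As in \cite{GGNS}, the boundary values will move slowly in the hyperbolic metric outside a small moving set.
The poles of $\Theta$ make that set small in the sense of Lemma~\ref{lem:upper}, simultaneously in all blocks.

\begin{lemma}\label{lem:carleson}
Let $N\in\N$ and $h>0$.
For each $n$, let $E_n$ be a union of at most one set of each of the following two kinds:
\begin{enumerate}
\item[(a)] an interval in $[-4,4]$ of length at most $h$, allowed only if $L_n>N$;
\item[(b)] an interval $V_{L_n+k}\cap\R$ with $k\leq m_n$ and $L_n+k>N$.
\end{enumerate}
Put $E=\bigcup_n\zeta_n^{-1}(E_n)$.
Then $W(\Phi,E)\leq C(h+1/N)$ for every admissible $\Phi$, with $C$ absolute.
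\end{lemma}

\begin{proof}
Let $F=\re\Phi$ on $\R$.
On $\zeta_n^{-1}(E_n)$, abbreviate $\theta_{L_n}(\zeta_n(x))$ and $\theta_{L_n}'(\zeta_n(x))$ to $\theta$ and $\theta'$.
Since $|U'|\leq1$, we have $F'\geq\Theta'\geq\theta'>0$ away from the poles.
By \eqref{eq:size} and \eqref{eq:theta},
\begin{equation}\label{eq:density}
\frac{|\Phi(x)+i|^2}{(1+x^2)F'(x)}
\leq\frac C{\theta'}\Bigl(1+\frac{\ell_n^2\theta^2}{\xi_n^2}\Bigr)
\leq\frac C{\theta'}+\frac{C\ell_n^2}{\xi_n^2}.
\end{equation}
For $t\in\R$, let $D_n(t)$ be the sum of the left side over the solutions $x\in\zeta_n^{-1}(E_n)$ of $F(x)=t$.

Cutting $E_n$ at the poles of $\theta_{L_n}$ leaves at most $9L_n$ intervals, each of which accounts for at most one solution.
At most $hL_n+2$ of them come from (a), and on these $\theta'\geq L_n>N$.
At most one comes from (b), and on it $\theta'>N$.
Therefore
\[
D_n(t)\leq C(h+1/N)+CL_n\ell_n^2/\xi_n^2.
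\]
If $|t-\xi_n|>\xi_n/2$, then \eqref{eq:size} forces $\ell_n|\theta|\geq\xi_n/4$ at every solution.
By \eqref{eq:theta}, $1/\theta'\leq C\ell_n^2/\xi_n^2$ there, and hence $D_n(t)\leq CL_n\ell_n^2/\xi_n^2$.
For a given $t$, this case applies to all $n$ with at most one exception.

If $E_n$ is nonempty, then $\ell_n\geq L_n+m_n>N$, and so $L_n\ell_n^2/\xi_n^2\leq100^{-n}/N$.
Consequently $\sum_nD_n\leq C(h+1/N)$ on $\R$.
Since $|\Phi-\overline a|\geq|F-\overline a|$, the substitution $t=F(x)$ on each interval gives
\[
W(\Phi,E)\leq\sup_{a\in\Pi}\int_\R\frac{\im a}{|t-\overline a|^2}\sum_nD_n(t)\,\dd t\leq C(h+1/N).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:sufficiency}
If $v\approx v'$, there are admissible functions $\Phi^t$, $0\leq t\leq1$, with $\Phi^0=\Phi_v$ and $\Phi^1=\Phi_{v'}$, such that $t\mapsto C_{\Phi^t}$ is continuous in $\mathcal C(H^p)$ for every $1\leq p<\infty$.
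\end{proposition}

\begin{proof}
For each $L$, choose $\beta_L$ with $|v-v'|\leq1/L$ on $\T(\beta_L)$.
Put $\delta_n=v'(\omega_n)-v(\omega_n)$.
Call $n$ \emph{passive} if $\omega_n\in\T(\beta_{L_n})$, and \emph{active} otherwise.
For passive $n$, set $u_n^t=u^v_n+t\delta_ng$.
For active $n$, choose $k_n\leq m_n$ with
\begin{equation}\label{eq:choice}
s_n(k_n)<\beta_{L_n}(k_n),
\end{equation}
and set
\[
u_n^t(\zeta)=u^v_n(\zeta)+t\delta_ng(\zeta)
+\delta_n\int_0^tR_{L_n,k_n,\lceil L_n\tau\rceil}(\zeta+i\gamma^n_{k_n})\,\dd\tau.
\]
The choice of $M_{L,k}$ ensures that $u_n^t\in\mathcal U_n$.
The integral vanishes at $t=1$ by Lemma~\ref{lem:runge}.
Thus the admissible functions $\Phi^t$ with blocks $u_n^t$ have the required endpoints.

Fix $N\in\N$ and $0\leq t<t'\leq1$.
For passive $n$, let $E_n$ be empty.
For active $n$, include $V_{L_n+k_n}\cap\R$ in $E_n$ if $L_n+k_n>N$.
If $n$ is active and $L_n>N$, also include the union of the intervals $I_{L_n,\lceil L_n\tau\rceil}$ over $t<\tau\leq t'$.
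This union is an interval of length at most $8(t'-t)+32/N$.
For $E=\bigcup_n\zeta_n^{-1}(E_n)$, Lemma~\ref{lem:carleson} gives
\begin{equation}\label{eq:exceptional}
W(\Phi^t,E)+W(\Phi^{t'},E)\leq C(t'-t+1/N).
\end{equation}

Write $\dot u_n$ for the derivative of $u_n^\tau$ with respect to $\tau$, at an irrational $\tau\in(t,t')$.
We claim that there is $K_N$, independent of $t$, $t'$ and $\tau$, such that
\begin{equation}\label{eq:speed}
\sum_n|\dot u_n(\zeta_n(x))|\leq K_Nw(x),\qquad x\in\R\setminus E.
\end{equation}
Each $\dot u_n$ is a difference of two members of $\mathcal U_n$.
By \eqref{eq:tails}, the terms with $x\notin Z_n$ therefore contribute at most $w(x)$ in total.
It remains to estimate the term with $x\in Z_n$.
Write $L=L_n$ and, for active $n$, $k=k_n$.
Recall that $w(x)\geq1/L$.

If $n$ is passive, then $|\dot u_n|=|\delta_ng|\leq C/L\leq Cw(x)$.

If $n$ is active and $L+k\leq N$, then \eqref{eq:choice} leaves only finitely many possibilities for the triple $(L,k,\gamma^n_k)$.
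Hence $|\dot u_n|$ is bounded independently of $n$, while $w(x)\geq1/N$.

If $n$ is active and $L\leq N<L+k$, then $\zeta_n(x)\notin V_{L+k}$.
By \eqref{eq:shift-R}, $|\dot u_n(\zeta_n(x))|\leq CN\leq CN^2w(x)$.

If $n$ is active and $L>N$, then $\zeta_n(x)$ lies in neither $V_{L+k}$ nor $I_{L,\lceil L\tau\rceil}$.
Estimate \eqref{eq:shift-R} gives
\[
|\dot u_n(\zeta_n(x))|\leq|(g-\widetilde g)(\zeta_n(x))|+2/L\leq Cw(x),
\]
because $g=\widetilde g$ on $[-3,3]$.
This proves \eqref{eq:speed}.

Integrating in $\tau$, we obtain $|\Phi^t-\Phi^{t'}|\leq K_N(t'-t)\im\Phi^t$ almost everywhere off $E$.
If $K_N(t'-t)\leq1/2$, Lemma~\ref{lem:upper} and \eqref{eq:exceptional} yield
\[
\|C_{\Phi^t}-C_{\Phi^{t'}}\|_{H^p\to H^p}^p\leq C_p\bigl(K_N^p(t'-t)^p+(t'-t)+1/N\bigr).
\]
Taking first $N$ large and then $t'-t$ small proves uniform continuity.
\end{proof}

On Bergman spaces no change of residues is needed.
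The following proof uses Moorhouse's device of lowering the weight exponent \cite{Moorhouse}.

\begin{proposition}\label{prop:bergman}
For all $v,v'\in[0,1]^\T$ and $\alpha>-1$, the symbols $\Phi^t=\Phi_{(1-t)v+tv'}$ define a continuous path in $\mathcal C(A^2_\alpha)$.
\end{proposition}

\begin{proof}
We first show that, for admissible $\Phi$ and $0<\eps<1/4$,
\begin{equation}\label{eq:depth}
\im\Phi(z)<\eps\quad\Longrightarrow\quad\Delta(z)\leq C\eps\,\Delta(\Phi(z)).
\end{equation}
If $\im\Phi(z)<\eps$, then $\im z<\eps$ and $\im U(z)<\eps$.
Since $|U'|\leq1$, we get $w(\re z)<2\eps$.
Thus, for some $n$ with $1/L_n<2\eps$, the point $\zeta=\zeta_n(z)$ satisfies $|\re\zeta|\leq3$ and $\im\zeta\leq1/L_n$.
Put $S=\im\theta_{L_n}(\zeta)/\im\zeta$.
Then $S\geq L_n/2$, $|\theta_{L_n}(\zeta)|^2\leq10S$ and $\im\Phi(z)\geq S\im z$.
By \eqref{eq:size},
\[
\frac{\Delta(z)}{\Delta(\Phi(z))}\leq\frac CS\Bigl(1+\frac{\ell_n^2S}{\xi_n^2}\Bigr)\leq\frac C{L_n},
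\]
which proves \eqref{eq:depth}.

Let $\varphi,\psi\in\mathcal S$ correspond to $\Phi^t,\Phi^{t'}$, and let $\dd A_\alpha$ be the weighted area measure of $A^2_\alpha$.
Their joint pullback measure $\mu$ is the sum of the images of $\rho(\varphi,\psi)^2\dd A_\alpha$ under $\varphi$ and $\psi$.
If $B_a$ denotes the hyperbolic disk about $a\in\D$ of a suitable fixed radius, then
\[
\|C_\varphi-C_\psi\|_{A^2_\alpha\to A^2_\alpha}^2\leq C_\alpha\sup_{a\in\D}\frac{\mu(B_a)}{(1-|a|^2)^{\alpha+2}};
\]
see \cite[Lemma~5.2 and its proof]{AY}.
Also, boundedness of composition operators gives $A_\eta(\varphi^{-1}(B_a))\leq C_\eta(1-|a|^2)^{\eta+2}$ for every $\eta>-1$, uniformly over admissible symbols.

By \eqref{eq:tails}, $|\Phi^t-\Phi^{t'}|\leq C|t-t'|$ on $\Pi$.
Suppose that this bound is less than $\eps/2$.
Where $\im\Phi^t\geq\eps/2$, we have $\rho(\varphi,\psi)\leq C|t-t'|/\eps$.
On the remaining set, \eqref{eq:depth} applies to both symbols.
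With $\vartheta=(\alpha+1)/2$, it gives $\dd A_\alpha\leq C_\alpha\eps^\vartheta(1-|\varphi|^2)^\vartheta\dd A_{\alpha-\vartheta}$ there, and likewise for $\psi$.
Hence
\[
\|C_\varphi-C_\psi\|_{A^2_\alpha\to A^2_\alpha}^2\leq C_\alpha\bigl(\eps^{-2}|t-t'|^2+\eps^\vartheta\bigr),
\]
and continuity follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Take $v_\bx$ from Proposition~\ref{prop:coding} and set $\varphi_\bx=\kappa\circ\Phi_{v_\bx}\circ\kappa^{-1}$.
This symbol depends continuously on $\bx$.
Proposition~\ref{prop:sufficiency} shows that (i) implies (ii), and (ii) clearly implies (iii).
Proposition~\ref{prop:necessity} shows that (iv) implies (i).

For $p=2$, (iii) implies (iv) because the essential norm is at most the norm.
For $p\neq2$, take $r=3$ if $p<2$ and $r=1$ if $p>2$.
Interpolation of Hardy spaces \cite[Chapter~XII, \S3]{Zygmund} gives $\vartheta\in(0,1)$ such that $D=C_\varphi-C_\psi$ satisfies
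\[
\|D\|_{H^2\to H^2}\leq C_p\|D\|_{H^p\to H^p}^{\vartheta}\|D\|_{H^r\to H^r}^{1-\vartheta}.
\]
The last factor stays bounded when $\varphi(0)$ and $\psi(0)$ stay in a compact subset of $\D$.
Thus the identity map from $\mathcal C(H^p)$ to $\mathcal C(H^2)$ is continuous, and again (iii) implies (iv).

The assertion about Bergman spaces is Proposition~\ref{prop:bergman}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complexity}]
Choose an analytic set $A\subset2^\N$ that is not Borel, and hence not co-analytic.
Let $\bx\mathrel{\mathsf E}\by$ mean that $\bx=\by$ or that both points belong to $A$.
Apply Theorem~\ref{thm:universal} and take $\varphi=\varphi_{\bx_0}$ for some $\bx_0\in A$.
Each of the three sets in (a) has preimage $A$ under the continuous map $\bx\mapsto\varphi_\bx$, so none of them is co-analytic.

Every Polish space is Borel isomorphic to a Borel subset of $2^\N$.
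An analytic equivalence relation on such a subset extends to one on $2^\N$ by making the other points singleton classes.
Theorem~\ref{thm:universal} therefore gives (b), and the same reductions for path components.

It remains to show that the path component relation is analytic.
Since $C_\varphi z=\varphi$, a path in $\mathcal C(H^p)$ is an element $(\varphi_t)$ of the Polish space $C([0,1],\mathcal S)$.
The norm $\|C_\varphi-C_\psi\|_{H^p\to H^p}$ is lower semicontinuous on $\mathcal S\times\mathcal S$, being a supremum of integral means over circles in $\D$.
For $j,k\in\N$, the condition
\[
\|C_{\varphi_t}-C_{\varphi_{t'}}\|_{H^p\to H^p}\leq1/k\quad\text{whenever }|t-t'|\leq1/j
\]
thus defines a closed subset $F_{j,k}$ of $C([0,1],\mathcal S)$.
The norm continuous paths form the Borel set $\bigcap_k\bigcup_jF_{j,k}$, and the path component relation is its image under the continuous endpoint map.
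It is therefore analytic, and hence complete.
The last assertion of (c) follows from \cite{FLR}.
\end{proof}

Components and path components agree on the family $\{\Phi_v\}$.
We do not know whether they agree on all of $\mathcal C(H^2)$, or whether the component relation is analytic; for that relation Theorem~\ref{thm:complexity} gives a lower bound on the complexity.
The theorems do not exclude explicit descriptions of particular components, of the isolated points, or of components within restricted classes of symbols.

\begin{thebibliography}{99}

\bibitem{AY} Q. Ai and R. Yang, \emph{Schatten and weak Schatten classes of composition operator differences on Bergman spaces}, arXiv:2611.23733.

\bibitem{Berkson} E. Berkson, \emph{Composition operators isolated in the uniform operator topology}, Proc. Amer. Math. Soc. \textbf{81} (1981), 230--232.

\bibitem{Bourdon} P. S. Bourdon, \emph{Components of linear-fractional composition operators}, J. Math. Anal. Appl. \textbf{279} (2003), 228--245.

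\bibitem{CCKP} B. R. Choe, K. Choi, H. Koo and I. Park, \emph{Compact difference of composition operators on the Hardy spaces}, Trans. Amer. Math. Soc. Ser. B \textbf{9} (2022), 733--756.

\bibitem{CCKY} B. R. Choe, K. Choi, H. Koo and J. Yang, \emph{Difference of weighted composition operators}, J. Funct. Anal. \textbf{278} (2020), 108401.

\bibitem{CM} C. C. Cowen and B. D. MacCluer, \emph{Composition Operators on Spaces of Analytic Functions}, CRC Press, 1995.

\bibitem{FLR} V. Ferenczi, A. Louveau and C. Rosendal, \emph{The complexity of classifying separable Banach spaces up to isomorphism}, J. Lond. Math. Soc. (2) \textbf{79} (2009), 323--345.

\bibitem{FRW} M. Foreman, D. J. Rudolph and B. Weiss, \emph{The conjugacy problem in ergodic theory}, Ann. of Math. (2) \textbf{173} (2011), 1529--1586.

\bibitem{GGNS} E. A. Gallardo-Guti\'errez, M. J. Gonz\'alez, P. J. Nieminen and E. Saksman, \emph{On the connected component of compact composition operators on the Hardy space}, Adv. Math. \textbf{219} (2008), 986--1001.

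\bibitem{Garnett} J. B. Garnett, \emph{Bounded Analytic Functions}, Academic Press, 1981.

\bibitem{HL} M. Hartz and M. Lupini, \emph{The classification problem for operator algebraic varieties and their multiplier algebras}, arXiv:1508.07044.

\bibitem{Kechris} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{KL} A. S. Kechris and A. Louveau, \emph{The classification of hypersmooth Borel equivalence relations}, J. Amer. Math. Soc. \textbf{10} (1997), 215--242.

\bibitem{KM} T. Kriete and J. Moorhouse, \emph{Linear relations in the Calkin algebra for composition operators}, Trans. Amer. Math. Soc. \textbf{359} (2007), 2915--2944.

\bibitem{LR} A. Louveau and C. Rosendal, \emph{Complete analytic equivalence relations}, Trans. Amer. Math. Soc. \textbf{357} (2005), 4839--4866.

\bibitem{MacCluer} B. D. MacCluer, \emph{Components in the space of composition operators}, Integral Equations Operator Theory \textbf{12} (1989), 725--738.

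\bibitem{MOZ} B. D. MacCluer, S. Ohno and R. Zhao, \emph{Topological structure of the space of composition operators on $H^\infty$}, Integral Equations Operator Theory \textbf{40} (2001), 481--494.

\bibitem{Moorhouse} J. Moorhouse, \emph{Compact differences of composition operators}, J. Funct. Anal. \textbf{219} (2005), 70--92.

\bibitem{MT} J. Moorhouse and C. Toews, \emph{Differences of composition operators}, Contemp. Math. \textbf{321} (2003), 207--213.

\bibitem{Rosendal} C. Rosendal, \emph{Cofinal families of Borel equivalence relations and quasiorders}, J. Symbolic Logic \textbf{70} (2005), 1325--1340.

\bibitem{SS} J. H. Shapiro and C. Sundberg, \emph{Isolation amongst the composition operators}, Pacific J. Math. \textbf{145} (1990), 117--152.

\bibitem{Zygmund} A. Zygmund, \emph{Trigonometric Series}, 2nd ed., Vol.~II, Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
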